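\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}\newtheorem{defn}{Definition}[subsection]
\theoremstyle{remark}\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{thm*}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\BSO}{B\mathrm{SO}}
\newcommand{\BO}{B\mathrm{O}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Br}{\operatorname{Br}}

\title{Domination by Surface Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
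We determine which homology classes are images of fundamental classes of surface bundles. Products of surfaces are known to be too few for this purpose, but twisted products suffice. Every closed oriented 4-manifold receives a map of degree one from a surface bundle over the surface of genus two. In dimension $n$, every integral homology class of every path-connected space is represented by an iterated surface bundle after multiplication by an integer depending only on $n$. The base genus two is optimal, and the multiplier can be dropped exactly when $n\le 4$. As applications we obtain, in each dimension, one iterated surface bundle whose finite covers dominate all closed oriented manifolds, and we show that every closed oriented manifold of even dimension is dominated by an aspherical symplectic manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
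A closed oriented manifold $E$ \emph{dominates} a closed oriented manifold $M$ of the same dimension if there is a map $E\to M$ of nonzero degree. Carlson and Toledo \cite{CT89} asked for simply described classes of manifolds whose members dominate all others. Several such classes have been found by cutting and pasting: the hyperbolized manifolds of Gromov and Davis--Januszkiewicz \cite{DJ91}, the finite covers of Gaifullin's universal manifolds \cite{Gai13}, and the negatively curved manifolds of Ontaneda \cite{Ont20}. Fine and Panov \cite{FP21} used the last of these to prove that symplectic manifolds dominate all manifolds of even dimension.

The most elementary candidates are the manifolds assembled from surfaces. Gromov \cite{Gro99} raised the problem of representing homology classes of even degree by products of surfaces, expecting that this is not always possible. Kotschick and L\"oh \cite{KL09} confirmed his expectation in a strong form: for example, no closed negatively curved manifold is dominated by a nontrivial product. Their obstruction comes from commuting subgroups of the fundamental group, and in general it says nothing about twisted products. What remains of Gromov's problem is therefore the following question.
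\[
\emph{Is every closed oriented manifold dominated by an iterated surface bundle?}
\]
In dimension three this is known: every closed oriented 3-manifold receives a map of degree one from a surface bundle over the circle (c.f. \cite{BW96}). To our knowledge the question has been open in every higher dimension, even when the target is a closed hyperbolic 4-manifold. In that case the bundles supplied by algebraic geometry cannot help, because no compact K\"ahler manifold dominates a real hyperbolic 4-manifold \cite{Sam86,CT89}.

We answer the question affirmatively in all dimensions. The method is to regard a surface bundle together with a map to a space $X$ as a cycle in the moduli space of surfaces equipped with a map to $X$. The main input is the theorem of Galatius and Randal-Williams \cite{GRW10} on the group completion of this moduli space. For simply connected $X$ its stable homology had been computed by Cohen and Madsen \cite{CM09}. It is essential for us that \cite{GRW10} makes no assumption on $\pi_1(X)$. The targets of interest are aspherical, and our induction also applies the theorem with $X$ replaced by a component of the moduli space itself.

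\subsection{Overview}

\subsubsection{Towers of surfaces}
By a \emph{tower} we mean a closed manifold obtained from a point or a circle by repeatedly passing to the total space of an oriented bundle whose fibers are closed connected surfaces of genus $\ge 2$. Towers are aspherical. In \S\ref{section_towers} we prove:

\begin{thm*}[\ref{thm_towers}]
For each $n\ge 1$ there is an integer $k_n\ge 1$ with the following property. For every path-connected space $X$ and every $z\in H_n(X;\ZZ)$, there are a tower $E$ of dimension $n$ and a map $f:E\to X$ with $f_*[E]=k_nz$.
\end{thm*}

In particular, every closed connected oriented $n$-manifold receives a map of degree $k_n$ from a tower.

\subsubsection{Surface bundles over surfaces}
In dimension four we can be exact. Let $\Omega_4(X)$ be the oriented bordism group of $X$.

\begin{thm*}[\ref{thm_four}]
Let $X$ be path-connected. A class in $\Omega_4(X)$ is represented by a surface bundle over a surface if and only if its signature is divisible by $4$. In that case, for every sufficiently large $g$, it is represented by a bundle with fiber genus $g$ and base genus $2$.
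\end{thm*}

\begin{thm*}[\ref{cor_degree_one}]
Every closed connected oriented 4-manifold receives a map of degree one from a surface bundle over the surface of genus $2$.
\end{thm*}

When $X$ is a point, the divisibility by 4 is due to Meyer \cite{Mey73}, and bundles of nonzero signature over a base of genus 2 were constructed by Bryan--Donagi \cite{BD02} and Baykur--Korkmaz \cite{BK23}. To lower the base genus for general $X$, we let a braid permute several copies of the fiber, as in Miller's work \cite{Mil86}. We then apply the commutator trick of Burago, Ivanov and Polterovich \cite{BIP08} inside a central extension by $\Omega_4(X)$.

In \S\ref{section_remarks} we show that these statements are sharp. The base genus cannot be lowered, the fiber genus cannot be bounded, and the integer $k_n$ can be taken to be 1 if and only if $n\le 4$.

\subsubsection{Applications}
Combining Theorem \ref{thm_towers} with results of Gaifullin and Thurston, we obtain in \S\ref{section_applications}:

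\begin{thm*}[\ref{thm_universal}]
For each $n\ge 1$ there is a tower $U$ of dimension $n$ such that every closed connected oriented $n$-manifold is dominated by a connected finite cover of $U$.
\end{thm*}

\begin{thm*}[\ref{thm_symplectic}]
Every closed connected oriented manifold of even dimension receives a map of positive degree from a closed aspherical symplectic manifold. In dimension four the degree can be taken to be one.
\end{thm*}

The second of these strengthens the theorem of Fine and Panov. Their symplectic manifolds are Donaldson submanifolds of twistor spaces, and that construction does not give asphericity.

\section{Setup}\label{section_setup}

Homology has integer coefficients unless otherwise indicated. The letter $X$ denotes a path-connected space with a base point $x_0$. Since we only consider maps from manifolds to $X$, we may and do replace $X$ by a CW approximation. Our convention for commutators is $[a,b]=aba^{-1}b^{-1}$.

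We write $\Omega_n(X)$ for oriented bordism. Since $\Omega_1=\Omega_2=\Omega_3=0$ and $\Omega_4\cong\ZZ$ by the signature, there are isomorphisms
\begin{equation}\label{eq_bordism}
\Omega_n(X)\cong H_n(X)\quad(n\le 3),\qquad\Omega_4(X)\cong H_4(X)\oplus\ZZ,
\end{equation}
the last one being $[M,f]\mapsto(f_*[M],\sign M)$. As $X$ is path-connected, every bordism class of positive dimension has a connected representative.

\subsection{Surface bundles and towers}

\begin{defn}
A \emph{surface bundle} is a smooth fiber bundle $\pi:E\to B$ over a closed connected oriented manifold, whose fibers are closed connected surfaces, together with an orientation of the vertical tangent bundle $T_\pi$. We orient $E$ by $TE\cong\pi^*TB\oplus T_\pi$.

A \emph{tower} is a manifold $E$ admitting a sequence of surface bundles
\[
E=E_m\longrightarrow E_{m-1}\longrightarrow\cdots\longrightarrow E_0,
\]
all of fiber genus $\ge 2$, in which $E_0$ is a point or a circle.
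\end{defn}

\begin{lemma}\label{lemma_basic}
Let $E$ be a tower.
\begin{itemize}
\item[(1)] $E$ is aspherical.
\item[(2)] $TE$ is a direct sum of oriented plane bundles and at most one trivial line bundle.
\item[(3)] Every connected finite cover of $E$ is a tower.
\end{itemize}
\end{lemma}

\begin{proof}
All three follow by induction on $m$. For (1) use the homotopy exact sequence, and for (2) the splitting of $TE$. For (3), let $E'\to E$ be a connected finite cover, and let $B'\to E_{m-1}$ be the finite cover corresponding to the image of $\pi_1(E')$. Then $E'\to B'$ is a bundle whose fibers are connected finite covers of the fibers of $E\to E_{m-1}$.
\end{proof}

\subsection{The moduli space of surfaces over $X$}\label{ss_moduli}

Consider the tangential structure
\[
\theta:\BSO(2)\times X\longrightarrow\BO(2).
\]
Up to a contractible choice, a $\theta$-structure on a surface is an orientation together with a map to $X$. Let $\cC_\theta$ be the cobordism category of $\theta$-surfaces \cite{GMTW09}. Fix a circle whose $\theta$-structure is the boundary of that of an oriented disc mapping constantly to $x_0$.

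\begin{defn}
Let $\mM(X)$ be the topological monoid, under concatenation, of connected $\theta$-cobordisms from this circle to itself which are standard along a fixed arc joining the two ends. This is the endomorphism monoid of the circle in the category $\cC_\theta^\bullet$ of \cite{GRW10}.
\end{defn}

The genus of the cobordism is constant on each path component of $\mM(X)$, and it is additive under multiplication.

Let $B$ be a closed connected oriented manifold. After a homotopy, a map $\varphi:B\to\mM(X)$ classifies a smooth bundle of connected oriented surfaces with trivialized boundary, together with a map from the total space to $X$ which sends the boundary to $x_0$. Gluing in two copies of $B\times D^2$, we obtain a surface bundle and a map
\[
\pi:E_\varphi\longrightarrow B,\qquad f_\varphi:E_\varphi\longrightarrow X.
\]

\begin{defn}\label{defn_based}
A pair $(E\to B,\ f:E\to X)$ consisting of a surface bundle and a map is \emph{based} if $E$ contains a trivial subbundle of discs $B\times D^2$ on which $f$ is constant with value $x_0$.
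\end{defn}

By construction, $(E_\varphi,f_\varphi)$ is based.

\begin{remark}
If $X=BG$ for a discrete group $G$, then $\mM(X)$ is a moduli space of surfaces $F$ equipped with a homomorphism $\pi_1(F)\to G$. The fundamental groups of its components are the stabilizers of these homomorphisms in mapping class groups. For surjections onto a finite group these are, apart from the boundary, the nonabelian level structures of Deligne and Mumford \cite{DM69}. The groups relevant to us are infinite.
\end{remark}

\subsection{The group completion}

Let
\[
\bT=MT\theta=MT\mathrm{SO}(2)\wedge X_+
\]
be the Thom spectrum of the negative of the universal oriented plane bundle over $\BSO(2)\times X$. The main theorem of \cite{GMTW09} is an equivalence $\Omega B\cC_\theta\simeq\Omega^\infty\bT$. On closed surfaces, viewed as endomorphisms of the empty manifold, it is given by the parametrized Pontryagin--Thom construction. We get a map of $H$-spaces
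\[
\alpha:\mM(X)\longrightarrow\Omega B\mM(X)\longrightarrow\Omega B\cC_\theta\simeq\Omega^\infty\bT.
\]

\begin{thm}[Galatius--Randal-Williams]\label{thm_GRW}
The monoid $\mM(X)$ is homotopy commutative, and $\alpha$ is a group completion. That is, $\alpha$ identifies $\pi_0(\Omega^\infty\bT)$ with the Grothendieck group of $\pi_0\mM(X)$ and induces an isomorphism
\[
H_*(\mM(X))\big[\pi_0\mM(X)^{-1}\big]\stackrel{\sim}{\longrightarrow}H_*(\Omega^\infty\bT).
\]
\end{thm}

\begin{proof}
Theorems A and B of \cite{GRW10} apply to a tangential structure in dimension two whose underlying space is path-connected and which exists on $S^2$. Both conditions hold for $\theta$. These theorems say that $\mM(X)$ is homotopy commutative and that $B\mM(X)\to B\cC_\theta$ is a weak equivalence onto a path component. The statement about homology is then the group completion theorem \cite{MS76}.
\end{proof}

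The counit $\varepsilon:\Sigma^\infty(\Omega^\infty\bT)_+\to\bT$ and the Thom isomorphism give homomorphisms
\[
\lambda:H_p(\Omega^\infty\bT)\stackrel{\varepsilon_*}{\longrightarrow}H_p(\bT)\cong H_{p+2}(\BSO(2)\times X),\qquad\tau:=\lambda\circ\alpha_*.
\]
We use the same letter for an oriented plane bundle and for its classifying map.

\begin{lemma}\label{lemma_tau}
Let $p\ge 1$.
\begin{itemize}
\item[(1)] For $y\in H_p(\Omega^\infty\bT)$ and $a\in\pi_0(\Omega^\infty\bT)$, we have $\lambda(y\cdot a)=\lambda(y)$.
\item[(2)] If $B$ is a closed connected oriented $p$-manifold and $\varphi:B\to\mM(X)$ is a map, then
\[
\tau(\varphi_*[B])=(T_\pi,f_\varphi)_*[E_\varphi].
\]
\end{itemize}
\end{lemma}

\begin{proof}
The composite of $\varepsilon$ with translation by $a$ is the sum of $\varepsilon$ and the map
\[
\Sigma^\infty(\Omega^\infty\bT)_+\longrightarrow S^0\stackrel{a}{\longrightarrow}\bT.
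\]
The latter vanishes on $H_p$ for $p\ge 1$, which proves (1).

Capping a cobordism with two fixed discs changes the corresponding loop in $B\cC_\theta$ by composing it with two fixed paths. Hence $\alpha\circ\varphi$ agrees, up to translation by a constant, with the Pontryagin--Thom map of the closed bundle $E_\varphi\to B$. By (1) we may ignore the translation. The adjoint of the Pontryagin--Thom map is the composite
\[
\Sigma^\infty B_+\longrightarrow E_\varphi^{-T_\pi}\longrightarrow\bT.
\]
The first arrow is the collapse map, which sends $[B]$ to the class corresponding to $[E_\varphi]$ under the Thom isomorphism. The second is the map of Thom spectra covering $(T_\pi,f_\varphi)$. This proves (2).
\end{proof}

\section{Representing homology classes by towers}\label{section_towers}

\subsection{Lifting a class to the moduli space}

The next proposition trades a homology class of $X$ for a class of degree two less in a single component of $\mM(X)$.

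\begin{prop}\label{prop_lift}
Let $M$ be a closed oriented smooth manifold of dimension $n\ge 3$, and let $f:M\to X$ be a map. Suppose $L$ is an oriented plane bundle on $M$ such that $TM$ and $L\oplus\RR^{n-2}$ are stably isomorphic as oriented bundles. Then there are a path component $\mM_0\subset\mM(X)$ of genus $\ge 2$ and a class $c\in H_{n-2}(\mM_0)$ with
\[
\tau(c)=(L,f)_*[M]\in H_n(\BSO(2)\times X).
\]
\end{prop}

\begin{proof}
Put $p=n-2\ge 1$. The stable isomorphism identifies $M^{-TM}$ with $\Sigma^{-p}M^{-L}$. The Pontryagin--Thom collapse for $M$ thus gives a map of spectra
\[
u:S^p\longrightarrow M^{-L}\longrightarrow\bT,
\]
whose Hurewicz class corresponds to $(L,f)_*[M]$ under the Thom isomorphism. View $u$ as an element of $\pi_p(\Omega^\infty\bT)$, and let $y\in H_p(\Omega^\infty\bT)$ be its Hurewicz class there. Then $y$ is supported on the component of zero, and $\lambda(y)=(L,f)_*[M]$.

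By Theorem \ref{thm_GRW}, there are $m\in\pi_0\mM(X)$ and $c'\in H_p(\mM(X))$ such that
\[
\alpha_*(c')=y\cdot\alpha(m).
\]
Write $c'=c_1+\cdots+c_r$ with $c_i$ supported on a component $m_i$. The right side is supported on the component $\alpha(m)$, so the equation stays true if we delete every $c_i$ with $\alpha(m_i)\ne\alpha(m)$.

The remaining $m_i$ are equal to $m$ in the Grothendieck group of the commutative monoid $\pi_0\mM(X)$. Hence there is a single $m'$ with $m_im'=mm'$ for all $i$. Multiplying $m'$ by a cobordism of genus 2 with constant map to $X$, we may assume that $m'$ has genus $\ge 2$. Now $c:=c'\cdot m'$ is supported on the component $\mM_0:=mm'$, and Lemma \ref{lemma_tau}(1) gives
\[
\tau(c)=\lambda\big(y\cdot\alpha(mm')\big)=\lambda(y)=(L,f)_*[M].\qedhere
\]
\end{proof}

\subsection{The induction}

Let $\pi_i^s$ be the $i$th stable homotopy group of spheres. It is finite for $i\ge 1$ by Serre's theorem. Put
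\[
s_n:=\prod_{i=1}^{n-1}|\pi_i^s|.
\]
The following fact is standard.

\begin{lemma}\label{lemma_framed}
For every $z\in H_n(X)$, there are a closed stably framed $n$-manifold $M$ and a map $f:M\to X$ with $f_*[M]=s_nz$.
\end{lemma}

\begin{proof}
In the Atiyah--Hirzebruch spectral sequence $E^2_{a,b}=H_a(X;\pi_b^s)$ for framed bordism, the classes represented by stably framed manifolds are the permanent cycles in $E^2_{n,0}=H_n(X)$. The only differentials which can be nonzero on this group are $d^r:E^r_{n,0}\to E^r_{n-r,r-1}$ with $2\le r\le n$. The target of $d^r$ is annihilated by $|\pi^s_{r-1}|$. Hence $s_nz$ is a permanent cycle.
\end{proof}

\begin{thm}\label{thm_towers}
Define $k_1=k_2=1$ and $k_n=s_nk_{n-2}$ for $n\ge 3$. For every path-connected space $X$, every $n\ge 1$ and every $z\in H_n(X)$, there are a tower $E$ of dimension $n$ and a map $f:E\to X$ such that
\[
f_*[E]=k_nz.
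\]
\end{thm}

\begin{proof}
We use induction on $n$, proving the statement for all $X$ at once. A class in $H_1(X)$ is represented by a loop. A class in $H_2(X)$ is represented by a connected surface, whose genus may be increased by adding handles.

Let $n\ge 3$. Apply Proposition \ref{prop_lift} to the manifold given by Lemma \ref{lemma_framed}, with $L$ trivial. We obtain a component $\mM_0$ of genus $\ge 2$ and a class $c\in H_{n-2}(\mM_0)$ such that $\tau(c)$ projects to $s_nz\in H_n(X)$.

The space $\mM_0$ is path-connected, so the induction hypothesis applies to it. There are therefore a tower $B$ of dimension $n-2$ and a map $\varphi:B\to\mM_0$ with $\varphi_*[B]=k_{n-2}c$. The manifold $E_\varphi$ is a tower of dimension $n$, and by Lemma \ref{lemma_tau}(2),
\[
(T_\pi,f_\varphi)_*[E_\varphi]=k_{n-2}\,\tau(c).
\]
Projecting to $X$ gives $(f_\varphi)_*[E_\varphi]=k_{n-2}s_nz=k_nz$.
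\end{proof}

Taking $X=M$ and $z=[M]$, we find:

\begin{cor}\label{cor_domination}
Every closed connected oriented $n$-manifold receives a map of degree $k_n$ from a tower.
\end{cor}

\section{Surface bundles over surfaces}\label{section_four}

In this section we remove the multiplier in dimension four by using nontrivial plane bundles $L$. We then reduce the genus of the base to 2.

\subsection{The bordism classes of surface bundles}

We will use the classical fact that if $e$ is an integral lift of $w_2(M)$ on a closed oriented 4-manifold $M$, then
\begin{equation}\label{eq_mod8}
\langle e^2,[M]\rangle\equiv\sign M\pmod 8.
\end{equation}

\begin{lemma}[c.f. \cite{Mey73}]\label{lemma_meyer}
Let $\pi:E\to B$ be a surface bundle over a surface, and let $e$ be the Euler class of $T_\pi$. Then $\langle e^2,[E]\rangle=3\sign E$, and $\sign E$ is divisible by $4$.
\end{lemma}

\begin{proof}
Since $TB$ is stably trivial, $p_1(E)=e^2$ and $e$ lifts $w_2(E)$. The first claim is the signature theorem. By (\ref{eq_mod8}) we get $3\sign E\equiv\sign E\pmod 8$, which is the second.
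\end{proof}

\begin{lemma}\label{lemma_plane}
Every class $\xi\in\Omega_4(X)$ of signature divisible by $4$ has a representative $(M,f)$ such that $TM$ is stably isomorphic to $L\oplus\RR^2$ for some oriented plane bundle $L$.
\end{lemma}

\begin{proof}
Start with any connected representative $(M',f')$. On a closed oriented 4-manifold $w_2$ has an integral lift, so choose such a lift $e'$ on $M'$. By (\ref{eq_mod8}) and the hypothesis on the signature,
\[
\langle e'^2,[M']\rangle-3\sign M'=8j\qquad\text{for some }j\in\ZZ.
\]
Let $M=M'\#(S^2\times S^2)$, and let $f$ be the composite of $f'$ with the collapse $M\to M'$. By (\ref{eq_bordism}), the pair $(M,f)$ still represents $\xi$.

Let $a,b$ be the standard basis of $H^2(S^2\times S^2)$, and put $e=e'+2a-2jb$. Then $e$ lifts $w_2(M)$, and
\[
\langle e^2,[M]\rangle=\langle e'^2,[M']\rangle-8j=3\sign M=\langle p_1(M),[M]\rangle.
\]
Let $L$ be the oriented plane bundle with Euler class $e$. The oriented virtual bundle $V=TM-L-\RR^2$ has $w_2(V)=0$. Since $H^4(M)\cong\ZZ$ has no torsion, it also has $p_1(V)=p_1(M)-e^2=0$. Thus $V$ lifts to $B\mathrm{Spin}$. This space is 3-connected, and $p_1$ is nonzero on a generator of $\pi_4(B\mathrm{Spin})\cong\ZZ$, so a map from $M$ to $B\mathrm{Spin}$ with $p_1=0$ is null-homotopic. Hence $V$ is stably trivial.
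\end{proof}

\begin{prop}\label{prop_four}
Every class $\xi\in\Omega_4(X)$ of signature divisible by $4$ is represented by a based surface bundle whose base and fiber have genus $\ge 2$.
\end{prop}

\begin{proof}
Take $(M,f)$ and $L$ as in Lemma \ref{lemma_plane}, and let $c\in H_2(\mM_0)$ be the class given by Proposition \ref{prop_lift}. Write $c=\varphi_*[B]$, with $B$ a connected surface of genus $\ge 2$. By Lemma \ref{lemma_tau}(2),
\[
(T_\pi,f_\varphi)_*[E_\varphi]=(L,f)_*[M]\in H_4(\BSO(2)\times X).
\]
Projecting to $X$ gives $(f_\varphi)_*[E_\varphi]=f_*[M]$. Pairing with the square of the universal Euler class gives $3\sign E_\varphi=3\sign M$, by Lemma \ref{lemma_meyer} and the choice of $L$. By (\ref{eq_bordism}), the based pair $(E_\varphi,f_\varphi)$ represents $\xi$.
\end{proof}

\subsection{Reducing the genus of the base}

\begin{prop}\label{prop_genus_two}
Let $(E\to B,f)$ be a based surface bundle with fiber genus $g$ over a surface of genus $h\ge 2$. Then $[E,f]\in\Omega_4(X)$ is also represented by a based surface bundle with fiber genus $hg$ over the surface of genus $2$.
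\end{prop}

\begin{proof}
Write $\omega=[E,f]$. The idea is to replace the $h$ handles of the base by $h$ copies of the fiber.

\medskip
\noindent\textbf{Step 1: A bundle over a configuration space.}
Let $C_h$ be the manifold of ordered $h$-tuples $(D_1,\ldots,D_h)$ of pairwise disjoint closed round discs in $\CC\subset S^2$. The symmetric group $S_h$ acts freely on it. Put
\[
W=(C_h\times B^h)/S_h.
\]
Then $W$ is a bundle over $C_h/S_h$ with fiber $B^h$, and it has a section given by a point $(b_0,\ldots,b_0)$ of the diagonal. The base $C_h/S_h$ is a classifying space for the braid group $\Br_h$. So $W$ is aspherical, with
\[
Q:=\pi_1(W)=\pi_1(B)^h\rtimes\Br_h,
\]
where braids act by permuting the factors.

Each $D_j$ is identified with $D^2$ by a translation and a positive scaling. We may therefore form the oriented connected sum of $S^2$ with the fibers $E_{b_1},\ldots,E_{b_h}$, along the discs $D_j\subset S^2$ and $\{b_j\}\times D^2\subset E_{b_j}$. This construction is $S_h$-equivariant, so it defines a bundle $\mathcal E\to W$ of closed connected oriented surfaces of genus $hg$. There is a map $\mathcal E\to X$ which is given by $f$ on the summands $E_{b_j}$ and is constant on the rest. Pulling back $\mathcal E$ defines a homomorphism
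\[
\beta:H_2(Q)=\Omega_2(W)\longrightarrow\Omega_4(X).
\]

Let $S$ be a closed connected oriented surface, and let $\psi=(\psi_1,\ldots,\psi_h):S\to B^h\subset W$ be a map into a fiber of $W$. We claim that
\begin{equation}\label{eq_beta}
\beta(\psi_*[S])=\Big(\sum_{j=1}^h\deg\psi_j\Big)\,\omega.
\end{equation}
Indeed, attaching 1-handles fiberwise gives a bordism over $X$ between $\psi^*\mathcal E$ and the disjoint union of $S\times S^2$ with the bundles $\psi_j^*E$. The map on $S\times S^2$ is constant, so this component is null-bordant. Pulling back $E$ defines a homomorphism $\ZZ=\Omega_2(B)\to\Omega_4(X)$ which sends $1$ to $\omega$, so $\psi_j^*E$ represents $(\deg\psi_j)\,\omega$. This proves (\ref{eq_beta}).

\medskip
\noindent\textbf{Step 2: A central extension.}
By the universal coefficient theorem, $\beta$ is evaluation of a class in $H^2(Q;\Omega_4(X))$. Hence there is a central extension
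\[
1\longrightarrow\Omega_4(X)\longrightarrow\widetilde Q\longrightarrow Q\longrightarrow 1
\]
with the following property. If $\prod_{i=1}^r[x_i,y_i]=1$ in $Q$, and $\psi:S\to W$ is the corresponding map from the surface of genus $r$, then for any lifts $\tilde x_i,\tilde y_i\in\widetilde Q$ we have
\begin{equation}\label{eq_extension}
\prod_{i=1}^r[\tilde x_i,\tilde y_i]=\beta(\psi_*[S]).
\end{equation}
Inside $\widetilde Q$ we write $\Omega_4(X)$ multiplicatively.

Let $H\le\widetilde Q$ be the preimage of the first factor of $\pi_1(B)^h$. Let $t\in\widetilde Q$ lift a braid which permutes the factors cyclically, and write $x^{(j)}=t^jxt^{-j}$. Then $H^{(0)},\ldots,H^{(h-1)}$ are the preimages of the $h$ factors.

These subgroups commute with one another. To see this, note that two elements of different factors define a map $\psi$ from a torus to $B^h$, each of whose coordinates $\psi_j$ factors through a circle. All the degrees in (\ref{eq_beta}) are then zero, so by (\ref{eq_extension}) the lifts of the two elements commute.

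\medskip
\noindent\textbf{Step 3: Two commutators.}
Let $a_1,b_1,\ldots,a_h,b_h\in H$ lift standard generators of $\pi_1(B)$, and put $c_j=[a_j,b_j]$. Applying (\ref{eq_beta}) and (\ref{eq_extension}) to the inclusion of the first factor of $B^h$ gives
\[
c_1c_2\cdots c_h=\omega.
\]
For $1\le j\le h-1$ put $p_j=c_{j+1}\cdots c_h$, and define
\[
u=\prod_{j=1}^ha_j^{(j-1)},\qquad v=\prod_{j=1}^hb_j^{(j-1)},\qquad w=\prod_{j=1}^{h-1}p_j^{(j-1)}.
\]
Since the subgroups $H^{(j)}$ commute with one another, $[u,v]=\prod_{j=1}^hc_j^{(j-1)}$. For the same reason, the identity $twt^{-1}=\prod_{j=1}^{h-1}p_j^{(j)}$ gives
\[
[t,w]=(p_1^{-1})^{(0)}\cdot\prod_{j=1}^{h-2}\big(p_jp_{j+1}^{-1}\big)^{(j)}\cdot p_{h-1}^{(h-1)}.
\]
Here $p_1^{-1}=\omega^{-1}c_1$, $p_jp_{j+1}^{-1}=c_{j+1}$ and $p_{h-1}=c_h$. Thus $[t,w]=\omega^{-1}[u,v]$. As $\omega$ is central, this says that
\[
[u,v]\,[w,t]=\omega.
\]
The images of $u,v,w,t$ in $Q$ therefore define a map $\psi:S\to W$ from the surface of genus 2, which we may take to be smooth. By (\ref{eq_extension}), the bundle $\psi^*\mathcal E$ represents $\omega$. Since $S$ is compact, some disc around $\infty\in S^2$ misses all the discs $D_j$ which occur in this family. Hence $\psi^*\mathcal E$ is based.
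\end{proof}

\begin{thm}\label{thm_four}
Let $X$ be a path-connected space and let $\xi\in\Omega_4(X)$. The following are equivalent.
\begin{itemize}
\item[(a)] The signature of $\xi$ is divisible by $4$.
\item[(b)] $\xi$ is represented by a surface bundle over a surface.
\item[(c)] For every sufficiently large $g$, the class $\xi$ is represented by a surface bundle with fiber genus $g$ over the surface of genus $2$.
\end{itemize}
\end{thm}

\begin{proof}
Clearly (c) implies (b), and (b) implies (a) by Lemma \ref{lemma_meyer}.

Assume (a). By Propositions \ref{prop_four} and \ref{prop_genus_two}, the class $\xi$ is represented by a based bundle over the surface $S$ of genus 2. Take the fiberwise connected sum with $S\times F$, where $F$ is a closed connected oriented surface and $S\times F$ maps constantly to $x_0$. Since $S\times F$ bounds, this does not change the bordism class, and it raises the fiber genus by the genus of $F$. This proves (c).
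\end{proof}

\begin{cor}\label{cor_degree_one}
Let $M$ be a closed connected oriented 4-manifold and let $s\in 4\ZZ$. For every sufficiently large $g$, there is a map of degree one to $M$ from a surface bundle with signature $s$, fiber genus $g$ and base genus $2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm_four} to $([M],s)\in H_4(M)\oplus\ZZ\cong\Omega_4(M)$.
\end{proof}

\begin{remark}
The proofs of Corollaries \ref{cor_domination} and \ref{cor_degree_one} use only the homotopy type of $M$, so $M$ need not be smooth. They give no estimate for the fiber genus, because Theorem \ref{thm_GRW} does not bound the element $m$ in the proof of Proposition \ref{prop_lift}.
\end{remark}

\section{Examples and remarks}\label{section_remarks}

\subsection{The multiplier}

\begin{prop}\label{prop_multiplier}
Every closed connected oriented $n$-manifold receives a map of degree one from a tower if and only if $n\le 4$. For $n\le 4$, Theorem \ref{thm_towers} holds with $k_n$ replaced by $1$.
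\end{prop}

\begin{proof}
For $n\le 2$ we already have $k_n=1$, and the case $n=4$ follows from Theorem \ref{thm_four}. For $n=3$, every class is represented by an oriented 3-manifold, and such a manifold is parallelizable. So Lemma \ref{lemma_framed} holds without the factor $s_3$, and the proof of Theorem \ref{thm_towers} gives multiplier 1.

Let $n\ge 5$, and let $E$ be a tower of dimension $n$. By Lemma \ref{lemma_basic}(2), $w_2(E)$ is the reduction of an integral class, so $\Sq^1w_2(E)=0$. As $E$ is oriented, its first Wu class vanishes and its second is $w_2(E)$. Hence for every $y\in H^{n-3}(E;\FF_2)$,
\begin{equation}\label{eq_wu}
\Sq^2\Sq^1y=w_2(E)\Sq^1y=\Sq^1\big(w_2(E)\,y\big)=0.
\end{equation}

On the Wu manifold $N=\mathrm{SU}(3)/\mathrm{SO}(3)$, which has dimension 5, we have
\[
\Sq^2\Sq^1w_2(N)=w_2(N)w_3(N)\ne 0.
\]
Let $M=N\times(S^1)^{n-5}$, and let $y\in H^{n-3}(M;\FF_2)$ be the product of $w_2(N)$ with the top class of the torus. By the Cartan formula, $\Sq^2\Sq^1y$ generates $H^n(M;\FF_2)$. By (\ref{eq_wu}) its pullback under any map $E\to M$ vanishes, so every such map has even degree.
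\end{proof}

\subsection{The genera of the base and of the fiber}

Let $\Sigma_r$ denote the closed oriented surface of genus $r$.

\begin{prop}
Let $r\ge 2$, and let $E\to B$ be a surface bundle over a surface which dominates $\Sigma_r\times\Sigma_r$. Then $B$ has genus at least $2$, and the fiber has genus at least $r$.
\end{prop}

\begin{proof}
The simplicial volume of $\Sigma_r\times\Sigma_r$ is positive, hence so is that of any manifold which dominates it \cite{Gro82}. Suppose $B$ has genus at most 1. After pulling back along a map of degree one if necessary, we may assume that $B$ is a torus. Then $E$ is the mapping torus of a diffeomorphism of a closed 3-manifold. Such a mapping torus has simplicial volume zero by a theorem of Bucher and Neofytidis \cite{BN20}, which is a contradiction.

Let $f:E\to\Sigma_r\times\Sigma_r$ have nonzero degree, and let $F$ be the fiber. The group $\Lambda=f_*\pi_1(E)$ has finite index in $\pi_1(\Sigma_r)^2$, and $K=f_*\pi_1(F)$ is normal in $\Lambda$. If $K$ were trivial, then $f$ would factor through $B$ up to homotopy, because its target is aspherical, and so $f$ would have degree zero.

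Hence the projection of $K$ to one of the factors is a nontrivial finitely generated normal subgroup of a finite index subgroup of $\pi_1(\Sigma_r)$. Such a subgroup has finite index, so it is a surface group of genus at least $r$. It is also a quotient of $\pi_1(F)$, so $F$ has genus at least $r$.
\end{proof}

\begin{remark}
The towers in Corollary \ref{cor_domination} cannot in general be made holomorphic. A map from a compact K\"ahler manifold to a closed real hyperbolic manifold vanishes on rational homology in degrees greater than 2 \cite{Sam86,CT89}. So a tower which dominates a hyperbolic manifold of even dimension $n\ge 4$ is not homotopy equivalent to a compact K\"ahler manifold. In particular it is not an iterated Kodaira fibration. By \cite{KL09}, it is not dominated by a product either.
\end{remark}

\section{Applications}\label{section_applications}

\subsection{A universal tower}

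Gaifullin \cite{Gai13} proved that for each $n$ there is a closed connected oriented $n$-manifold $R$ such that every closed connected oriented $n$-manifold is dominated by a finite cover of $R$. He also observed that this property passes to manifolds which dominate $R$. We recall the short argument.

\begin{thm}\label{thm_universal}
For each $n\ge 1$ there is a tower $U$ of dimension $n$ such that every closed connected oriented $n$-manifold is dominated by a connected finite cover of $U$. For $n=4$, one may take $U$ to be a surface bundle over the surface of genus $2$.
\end{thm}

\begin{proof}
By Corollary \ref{cor_domination}, or by Corollary \ref{cor_degree_one} if $n=4$, there is a map $U\to R$ of degree $d\ne 0$ from a tower of the required kind.

Given $M$, choose a finite cover $R'\to R$ which dominates $M$. Passing to a component, we may assume that $R'$ is connected. The fiber product $U\times_RR'$ is a finite cover of $U$, and it maps to $R'$ with total degree $d$. One of its components therefore dominates $R'$, and hence dominates $M$.
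\end{proof}

By Lemma \ref{lemma_basic}(3), the covers which occur in Theorem \ref{thm_universal} are again towers.

\subsection{Aspherical symplectic domination}

\begin{thm}\label{thm_symplectic}
Every closed connected oriented manifold of even dimension $n\ge 2$ receives a map of degree $k_n$ from a closed aspherical symplectic manifold, taken with its symplectic orientation. For $n=4$ it receives such a map of degree one.
\end{thm}

\begin{proof}
By Corollaries \ref{cor_domination} and \ref{cor_degree_one} and Lemma \ref{lemma_basic}(1), it suffices to show that a tower of even dimension has a symplectic form inducing its orientation.

Let $\pi:E\to B$ be a surface bundle of fiber genus $\ge 2$, and suppose that $B$ has such a form $\omega_B$. The negative of the Euler class of $T_\pi$ pairs positively with the fiber. By Thurston's construction \cite{Thu76}, there is a closed 2-form $\eta$ on $E$ which restricts to a positive area form on every fiber. For large $t$, the form $\eta+t\,\pi^*\omega_B$ is symplectic and induces the orientation of $E$. The claim follows by induction on the length of the tower.
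\end{proof}

\end{document}
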